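\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ass}[thm]{Assumption}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
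\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{On Non-liftable Modular Forms of Partial Weight One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a unitary Shimura curve over any totally real field other than $\QQ$, the logarithm of the
number of Katz modular forms of partial weight one, counted modulo those that lift to
characteristic zero, is determined asymptotically, prime by prime, as the remaining weights grow.
The answer is given by logarithmic derivatives of Artin $L$-functions. For fixed large weights,
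this number is shown to grow at least exponentially with the index of the level.
\end{abstract}

\section{Introduction}

Let $\omega$ be the Hodge bundle on the modular curve $X_1(N)$ over $\ZZ[1/N]$. A Katz modular form
of weight one modulo $p^m$ is a section of $\omega/p^m\omega$, and the obstruction to lifting it to
characteristic zero is a torsion class in $H^1(X_1(N),\omega)$. Mestre discovered that such classes
exist (\cite{Ed}, Appendix~A), and their arithmetic meaning is by now well understood.
Wiese \cite{Wi} proved, under mild hypotheses, that the Galois representation with values in the
weight one Hecke algebra modulo~$p$ is unramified at~$p$. Calegari and Geraghty \cite{CG} identified
the integral Hecke algebra, in the minimal case, with a deformation ring. For Hilbert modular forms
see \cite{DDW} and~\cite{ERX}.

These results do not say how much torsion there is. The computations of Schaeffer \cite{Sc} suggest
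that it grows at least exponentially with the level. For the singular cohomology of arithmetic groups,
growth of torsion was proved by Bergeron and Venkatesh \cite{BV} as the level increases, and by
Marshall and M\"uller \cite{MaMu} as the weight increases. Both proofs estimate an analytic torsion by
means of a spectral gap. A form of weight one generates a limit of discrete series, so that there is
no such gap, and we know of no earlier asymptotic formula for the torsion in weight one.

In this article we prove such a formula for forms on Shimura curves which have weight one at the
indefinite place. We also find how the torsion is distributed among the primes.

Let $F$ be a totally real field of degree $d\ge 2$ with real embeddings $\tau_1,\dots,\tau_d$.
Let $\cX$ be a geometrically connected unitary Shimura curve of genus~$g$ attached to~$F$, with
signature $(1,1)$ at $\tau_1$ and $(2,0)$ at the other places. We take it over a ring
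$R=\cO_K[1/N]$ over which it has good reduction; Assumption~\ref{ass:main} lists all that is needed.
The curve carries a Hodge line bundle~$\omega$, belonging to~$\tau_1$, and bundles
$\cH_2,\dots,\cH_d$ of rank~$2$, belonging to the other places. For
$n=(n_2,\dots,n_d)\in\ZZ_{\ge0}^{d-1}$ put
$$ \cV_n=\omega\otimes\bigotimes_{i=2}^d\Sym^{n_i}\cH_i,\qquad
   r(n)=\rk\cV_n=\prod_{i=2}^d(n_i+1),\qquad |n|=\max_i n_i .$$
The Katz modular forms of weight $(1,n_2+2,\dots,n_d+2)$ with coefficients in an $R$-module~$\Lambda$
are the elements of $M_n(\cX;\Lambda)=H^0(\cX,\cV_n\otimes_R\Lambda)$. The failure of lifting, modulo
all prime powers at once, is measured by the finite $R$-module
$$ T_n(\cX)=\coker\big(M_n(\cX;K)\to M_n(\cX;K/R)\big)\;\cong\;H^1(\cX,\cV_n)_\tors .$$

Let $G$ be the Galois group over $\QQ$ of the normal closure of $F$ in~$K$. It permutes the~$\tau_i$.
For a maximal ideal $\fq$ of $R$ above~$p$, with arithmetic Frobenius $\Frob_\fq\in G$, put
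$$ \Sigma_i(\fq)=\{\,j\ge1 \mid \Frob_\fq^j\circ\,\tau_i=\tau_1\,\},\qquad
   c_i(\fq)=\sum_{j\in\Sigma_i(\fq)}p^{-2j}.$$
For $\gamma\in G$, let $\alpha_i(\gamma)$ be the proportion of the conjugates of $\gamma$ that take
$\tau_i$ to~$\tau_1$. Expand this class function in irreducible characters as
$\alpha_i=\sum_\chi a_{i,\chi}\,\chi$ and put
$$ C_i=-\sum_\chi a_{i,\chi}\,\frac{L_N'(2,\chi)}{L_N(2,\chi)} .$$
The subscript means that the Euler factors at the primes dividing $N$ are omitted.

\begin{thm}\label{thm:main}
The constants $C_2,\dots,C_d$ are positive, and the following statements hold as $|n|\to\infty$.
\begin{enumerate}[(a)]
\item We have
$$ \frac{\log\#T_n(\cX)}{[K:\QQ]}\;\sim\;\frac{g-1}{6}\,r(n)\sum_{i=2}^d C_i\,n_i^2 .$$
\item For every maximal ideal $\fq$ of~$R$, of residue characteristic~$p$, we have
$$ \frac{\log_p\#T_n(\cX)[\fq^\infty]}{[K_\fq:\QQ_p]}
   \;=\;\frac{g-1}{6}\,r(n)\Big(\sum_{i=2}^d c_i(\fq)\,n_i^2+o(|n|^2)\Big).$$
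\end{enumerate}
\end{thm}

No relation between the sizes of the $n_i$ is required. When they are all equal, only zeta functions
remain.

\begin{cor}\label{cor:parallel}
In weight $(1,k,\dots,k)$ we have, as $k\to\infty$,
$$ \frac{\log\#T_n(\cX)}{[K:\QQ]}\;\sim\;\frac{g-1}{6}
   \left(\frac1d\,\frac{\zeta_{F,N}'(2)}{\zeta_{F,N}(2)}-\frac{\zeta_N'(2)}{\zeta_N(2)}\right)k^{d+1}.$$
\end{cor}

\begin{proof}
We have $\alpha_1+\dots+\alpha_d=1$, and $d\alpha_1$ is the permutation character of $G$ on the~$\tau_i$.
\end{proof}

The lower bound in Theorem~\ref{thm:main} is uniform in the level. For a finite \'etale cover
$\cX'\to\cX$, define $M_n(\cX';\Lambda)$ and $T_n(\cX')$ by pulling back~$\cV_n$.

\begin{thm}\label{thm:level}
Let $\cX'\to\cX$ be a finite \'etale cover of degree~$u$. In the following statements, `large' does not
depend on~$\cX'$.
\begin{enumerate}[(a)]
\item Let $\varepsilon>0$. If $|n|$ is large, then
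$\log\#T_n(\cX')\ge(1-\varepsilon)\,u\,\log\#T_n(\cX)$.
\item Let $\fq$ and $i$ be such that $c_i(\fq)>0$. If $n_i=|n|$ is large, then
$$ \dim_{R/\fq}M_n(\cX';R/\fq)\ge\frac{(g-1)\,c_i(\fq)}{7d}\,u\,r(n)\,|n|,
   \qquad\text{whereas}\qquad \dim_K M_n(\cX';K)\le g\,u\,r(n).$$
\end{enumerate}
\end{thm}

Thus, in any fixed large weight, the torsion grows at least exponentially with the index in every tower
of congruence covers whose level is supported at~$N$.

The proofs have two parts. Modulo a prime~$\fq$, the bundle $\cH_i$ becomes unstable after Frobenius
pull-back as soon as $\Sigma_i(\fq)$ is not empty. In Section~\ref{sec:local} we remove this instability
on finite covers of~$\cX$ by a sequence of modifications, one for each $j\in\Sigma_i(\fq)$. The one
for~$j$ is made modulo $p^{1/p^j}$ along a $p^j$-th root of a Hodge line bundle, and this is the origin
of the term~$p^{-2j}$. It remains to exclude a contribution from large primes and from elements of very
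large order. For this we use forms of partial weight one in characteristic zero, namely Taylor
coefficients of theta functions. Section~\ref{sec:mf} shows that they are integral, small and without
common zeros. The two parts are combined in Section~\ref{sec:proof}, and Section~\ref{sec:examples}
contains examples. No spectral theory is used.

Several of the ideas come from earlier work. The Frobenius instability of the bundles $\cH_i$ was
studied by Sheng, Zhang and Zuo~\cite{SZZ}. Modifying a bundle along an unstable fibre goes back to
Langton~\cite{La}, and passing to covers of a $p$-adic curve in order to obtain a better reduction is in
the spirit of Deninger and Werner~\cite{DW}. Symmetric powers on arithmetic surfaces were used by
Moriwaki~\cite{Mo}, and small generating sections by Zhang~\cite{Zh}. Our way of differentiating theta
functions follows Sprang~\cite{Sp}; see also~\cite{BK}. That valuations of $p$-adic periods are
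logarithmic derivatives of Euler factors was observed by Colmez~\cite{Co}, and the shape of the
constants $C_i$ is the one suggested by the conjectures of Maillot and R\"ossler \cite{MR} on
arithmetic Chern classes.

Our results have definite limits. They say nothing about $F=\QQ$ or about parallel weight one, where the
growth of the torsion remains open. We do not prove an upper bound that is uniform in the level.
If $\Frob_\fq$ fixes~$\tau_1$, which is the case in which one expects the Galois representations to be
unramified at a prime above~$p$, we only show that $\fq$ does not contribute to the leading term.
Finally, the leading term does not distinguish weight one from any other fixed weight at~$\tau_1$: the
proof of Theorem~\ref{thm:main} works with any fixed line bundle in place of the factor~$\omega$
in~$\cV_n$.

\section{Modular forms of partial weight one}\label{sec:mf}

This section fixes the setting and constructs the small integral forms needed for the upper bound.

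\begin{ass}\label{ass:main}
The following data are given.
\begin{itemize}
\item $E$ is a totally imaginary quadratic extension of~$F$, and $K\subset\CC$ is a number field containing
all conjugates of~$E$. The integer $N\ge1$ is divisible by all primes that ramify in~$E$, and
$R=\cO_K[1/N]$.
\item $\cX$ is a smooth projective curve over $R$ with geometrically connected fibres of genus $g\ge2$.
\item $f:\cA\to\cX$ is an abelian scheme of relative dimension~$2d$, with an action of $\cO_E$ and a
polarisation~$\lambda$ whose Rosati involution induces complex conjugation on~$\cO_E$.
\end{itemize}
The bundle $\cH=H^1_\dR(\cA/\cX)$ and its Hodge subbundle $\omega_\cA$ split into eigenbundles
$\omega_\sigma\subseteq\cH_\sigma$, indexed by the embeddings $\sigma:E\to K$, and each $\cH_\sigma$ has
rank~$2$. We assume that the $\tau_i$ have extensions $\sigma_i$ to~$E$ such that
\begin{itemize}
\item $\omega:=\omega_{\sigma_1}$ is a line bundle of degree $g-1$ on the fibres of~$\cX$,
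\item $\omega_{\sigma_i}=\cH_{\sigma_i}=:\cH_i$ for $i=2,\dots,d$.
\end{itemize}
\end{ass}

A connected component of a unitary Shimura curve of neat level and of the above signature, with its
universal abelian scheme (see \cite{Ko}, \S5), has such a model for suitable $K$ and~$N$. It is
projective because the unitary group is anisotropic, and the degree of $\omega$ is given by the
Kodaira--Spencer isomorphism. From now on the index $i$ runs from $2$ to~$d$.

\subsection*{Katz modular forms}

Write $\cS_n=\bigotimes_i\Sym^{n_i}\cH_i$, so that $\cV_n=\omega\otimes\cS_n$. The isomorphism
$T_n(\cX)\cong H^1(\cX,\cV_n)_\tors$ comes from the cohomology sequence of $0\to R\to K\to K/R\to0$,
tensored with~$\cV_n$.

\begin{lem}\label{lem:basic}
\begin{enumerate}[(a)]
\item Every $\cH_\sigma$ has degree~$0$ on the fibres of~$\cX$. If $\sigma$ lies above~$\tau_1$, then
$\omega_\sigma$ is a line bundle of degree $g-1$. Otherwise $\omega_\sigma$ is $0$ or~$\cH_\sigma$.
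\item On the generic fibre $\cX_K$, and on every connected finite \'etale cover of it, $\cS_n$ is
semistable of degree~$0$.
\end{enumerate}
\end{lem}

\begin{proof}
Ranks, degrees and semistability can be checked over~$\CC$. There $\cH_\sigma$ carries the Gauss--Manin
connection, so it has degree~$0$. The polarisation identifies $\omega_{\bar\sigma}$ with the dual of
$\cH_\sigma/\omega_\sigma$, which gives~(a). The bundle $\cH_i$ is a polarised complex variation of Hodge
structure with a single Hodge type, hence it is flat unitary. So is~$\cS_n$, which gives~(b).
\end{proof}

\subsection*{Expansions at a point}

Cohomology commutes with flat base change, so the statements of the introduction are not affected when
$K$ is replaced by a finite extension. We may therefore assume that $\cX\to\Spec R$ has a section. Its
image $D$ is an ample divisor. After a further extension, $\omega$, the $\cH_i$ and $\cO(D)$ are free
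on~$D$.

For large~$b$, a generator of $\cO(bD)|_D$ lifts to a global section of $\cO(bD)$, whose non-vanishing
locus is an affine neighbourhood of~$D$. Shrinking it, we obtain an affine open $\cX^\circ\supset D$ on
which $D$ has an equation~$z$ and on which $\omega$ and the $\cH_i$ are free. We fix bases. A section $s$
of $\cS_n(mD)$ or of $\cV_n(mD)$ over $\cX$ then has an expansion
$$ z^m s=\sum_{e}\sum_{b\ge0}s_{e,b}\,z^b\,e\qquad(s_{e,b}\in R),$$
where $e$ runs through the monomials in the basis vectors. This replaces the $q$-expansion.

For a place $v$ of~$K$, let $|\cdot|_v$ be the absolute value extending the usual real or $\ell$-adic one
on~$\QQ$. For $0<\rho\le1$ put
$$ \|s\|=\max_{v\mid N\infty}\ \sum_{e,b}|s_{e,b}|_v\,\rho^b .$$
Then $\|ss'\|\le\|s\|\,\|s'\|$. Regular functions are analytic at every place and $\cO(\cX^\circ)$ is a
finitely generated $R$-algebra. Hence, once $\rho$ is small enough, $\|s\|$ is finite for all $n$, $m$
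and~$s$.

\subsection*{Derivatives of theta functions}

Let $\cP$ be the Poincar\'e bundle and $\cL=(1,\lambda)^*\cP$. It is rigidified along the zero section.
On each geometric fibre it is the square of an ample line bundle and thus has no base points. The sheaf
$f_*\cL$ is a vector bundle whose formation commutes with base change.

Let $\cA^\natural$ be the universal vector extension of~$\cA$. We use the following facts
(\cite{MaMe}, Chapter~I, and \cite{De}, 10.2.7). The bundle of invariant differentials of $\cA^\natural$
is~$\cH$, and $\cA^\natural\to\cA$ induces the inclusion $\omega_\cA\subset\cH$. The pull-back of $\cP$ to
$\cA^\natural\times_\cX(\cA^\vee)^\natural$ has a canonical connection relative to~$\cX$, which is
compatible with homomorphisms of abelian schemes and with the two partial group laws of~$\cP$.

Consequently the pull-back $\cL^\natural$ of $\cL$ to $\cA^\natural$ has an $\cO_\cX$-linear connection
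$\nabla:\cL^\natural\to\cL^\natural\otimes\cH$. If $\beta\in\cO_E$ is such that $b=\beta\bar\beta$ lies
in~$\ZZ$, then $\beta^\vee\lambda\beta=b\lambda$, and the resulting isomorphism
\begin{equation}\label{eq:beta}
\beta^*\cL\cong\cL^{\otimes b}
\end{equation}
of rigidified line bundles is horizontal on~$\cA^\natural$.

Fix~$i$. Compose $\nabla$ with the projection $\cH\to\cH_i$, apply this operator $j$ times, pass from
$\cH_i^{\otimes j}$ to the symmetric power, and restrict to the zero section. The result is an
$\cO_\cX$-linear map
$$ \Theta_{i,j}:f_*\cL\longrightarrow\Sym^j\cH_i ,$$
defined over~$R$. Let $x\in\cX(\CC)$ and $s\in H^0(\cA_x,\cL)$. Then $\Theta_{i,j}(s)$ is the binary form on
$\cH_{i,x}^\vee\subset\Lie\cA_x^\natural$ given by $\Theta_{i,j}(s)(\eta)=(\nabla_\eta^j s)(0)$.
The essential feature is that the source of $\Theta_{i,j}$ does not depend on~$j$: the weight grows at
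$\tau_i$ and stays fixed at~$\tau_1$.

\begin{lem}\label{lem:size}
Let $a\ge0$ and $s\in H^0(\cX,(f_*\cL)(aD))$. If $\rho$ is small enough, then there is a constant $A$ such
that $\|\Theta_{i,j}(s)\|\le(Aj)^j$ for all $j\ge1$.
\end{lem}

\begin{proof}
Consider the $K$-point of $\cA^\natural$ where the zero section meets the fibre over~$D$. Choose local
parameters $z,y_1,\dots,y_{4d}$ at this point such that the $y_h$ vanish on the zero section. Choose also a
local generator of $\cL^\natural$ which is $1$ along the zero section. If $e_1,e_2$ is the basis
of~$\cH_i$, then the $\cH_i$-component of $\nabla$ is $e_1\partial_1+e_2\partial_2$, with operators of the
form
$$ \partial_l=g_{l,0}+\sum_h g_{l,h}\,\frac{\partial}{\partial y_h}.$$

Fix $v\mid N\infty$. For a power series $\Psi$ in $z$ and the $y_h$, let $\|\Psi\|_\kappa$ be the sum of the
absolute values of its coefficients, the one of a monomial of degree $b$ being weighted by~$\kappa^b$.
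Take $\rho$ so small that $z^as$ and the $g_{l,h}$ have finite norm for $\kappa=2\rho$. The binomial
theorem gives $b(\kappa-\varepsilon)^{b-1}\varepsilon\le\kappa^b$, and $|b|_v\le b$. Hence
$$ \|\partial\Psi/\partial y_h\|_{\kappa-\varepsilon}\le\varepsilon^{-1}\|\Psi\|_\kappa .$$
Applying this $j$ times with $\varepsilon=\rho/j$ shows that
$\|\partial_{l_1}\cdots\partial_{l_j}(z^as)\|_\rho\le(A'j)^j$ for a constant~$A'$. Now set $y_h=0$ and sum
over the $2^j$ choices of $(l_1,\dots,l_j)$.
\end{proof}

\begin{lem}\label{lem:zeros}
For every sufficiently large integer $k$ the following holds. For all $x\in\cX(\CC)$ and all non-zero
$\eta\in\cH_{i,x}^\vee$ there are $s\in H^0(\cA_x,\cL)$ and $j$ with $k\le j\le4k$ such that
$\Theta_{i,j}(s)(\eta)\ne0$.
\end{lem}

\begin{proof}
On each $\cA_x$ give $\cL$ the hermitian metric $|\cdot|$ which has translation invariant curvature and is
normalised by the rigidification. This metric varies continuously with~$x$, and \eqref{eq:beta} is an
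isometry. As $\cL$ has no base points on the fibres and $\cA(\CC)$ is compact, there is a constant $c$,
independent of~$x$, such that $H^0(\cA_x,\cL)$ has a basis $(s_h)$ with
\begin{equation}\label{eq:compact}
c^{-1}\le\sum_h|s_h|^2\le c\qquad\text{on }\cA_x .
\end{equation}

Pull $\cL^\natural$ back along $\CC\to\cA_x^\natural$, $t\mapsto\exp(t\eta)$. Let $s_0(t)$ be the horizontal
section with $s_0(0)=1$, and put $\psi(t)=-\log|s_0(t)|$. This is a smooth function on~$\CC$. Since $\beta$
multiplies $\eta$ by $\sigma_i(\beta)$, the isomorphism \eqref{eq:beta} gives
$$ \psi(\sigma_i(\beta)t)=\beta\bar\beta\,\psi(t)\qquad\text{whenever }\beta\bar\beta\in\ZZ .$$
Taking $\beta=2$ shows that $\psi$ is a real quadratic form, say
$\psi(t)=c'|t|^2+\mathrm{Re}(c''t^2)$. The field $E$ contains elements of relative norm~$1$ other than
$\pm1$, so we can also take a $\beta$ with $\beta\ne\bar\beta$. Then $\sigma_i(\beta)^2\ne\beta\bar\beta$,
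whence $c''=0$. Because $\omega_{\sigma_i}=\cH_i$, the image of $\eta$ in $\Lie\cA_x$ is not zero. The
curvature of $\cL$ is positive, so $c'>0$. We rescale $\eta$ to make $c'=1$.

Write $s_h(\exp(t\eta))=G_h(t)s_0(t)$. The function $G_h$ is entire, and its $j$-th derivative at~$0$ is
$\Theta_{i,j}(s_h)(\eta)$. Put $b_j=j!^{-2}\sum_h|\Theta_{i,j}(s_h)(\eta)|^2$. Parseval's formula on the
circle $|t|^2=y$ and \eqref{eq:compact} give
$$ c^{-1}\mathrm{e}^{2y}\le\sum_{j\ge0}b_jy^j\le c\,\mathrm{e}^{2y}\qquad(y>0).$$
Suppose that $b_j=0$ for $k\le j\le4k$. Then
$$ c^{-1}\mathrm{e}^{2k}\le\sum_jb_jk^j
   \le2^k\sum_jb_j(k/2)^j+2^{-4k}\sum_jb_j(2k)^j
   \le c\,(2\mathrm{e})^k+c\,(\mathrm{e}^4/16)^k .$$
Both $2\mathrm{e}$ and $\mathrm{e}^4/16$ are smaller than~$\mathrm{e}^2$, so this bounds $k$ in terms
of~$c$.
\end{proof}

\begin{prop}\label{prop:small}
There are a radius~$\rho$, an integer $a\ge2g$ and a constant $A\ge1$ with the following property. Let $k$ be
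sufficiently large, and put $l=(4k)!$ and $m_1=al/k$. Then for each $i$ there is a finite set
$U_i\subset H^0(\cX,(\Sym^l\cH_i)(m_1D))$ such that
\begin{enumerate}[(a)]
\item $\|\vartheta\|\le(Ak)^l$ for all $\vartheta\in U_i$,
\item $U_i$ generates the line bundle $\cO(l)(m_1D)$ on the projective bundle $\Proj\Sym\cH_i$
over~$\cX_K$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $a\ge2g$ such that $(f_*\cL)(aD)$ and $\cO(aD)$ are generated by global sections, and fix finite
sets of generators $s$ and~$y$, respectively. Choose $\rho$ such that Lemma~\ref{lem:size} applies to all
these $s$ and all~$i$. Let $U_i$ consist of the products
$$ \Theta_{i,j}(s)^{l/j}\,y^{\,l/k-l/j}\qquad(k\le j\le4k).$$
Lemma~\ref{lem:size} gives~(a) and Lemma~\ref{lem:zeros} gives~(b).
\end{proof}

\section{The torsion at one prime}\label{sec:local}

In this section we count the torsion classes at a fixed prime whose order is at most exponential in~$|n|$.

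\begin{notat}\label{notat:local}
\begin{itemize}
\item $\fq$ is a maximal ideal of $R$ above~$p$, and $\cX_\fq$ is the base change of $\cX$ to the completion
of $R$ at~$\fq$. We write $X=\cX\otimes R/\fq$, $\Sigma_i=\Sigma_i(\fq)$ and $c_i=c_i(\fq)$.
\item $\phi$ is the permutation of the embeddings $\sigma:E\to K$ such that $\phi\sigma\equiv\sigma^p$
modulo~$\fq$ on~$\cO_E$. Thus $j\in\Sigma_i$ if and only if $\phi^j\sigma_i$ lies above~$\tau_1$.
\item For each $\sigma$ we fix a line subbundle $\cK_\sigma$ of $\cH_\sigma|_X$.
\item $\varpi_j=p^{1/p^j}$ is a compatible system of roots of~$p$, and $\Fr$ is the absolute Frobenius.
\item Degrees of bundles on curves in characteristic~$p$ are taken over~$\FF_p$, and components are counted
with their multiplicities. Thus $\omega$ has degree $\Delta=(g-1)[K_\fq:\QQ_p]$ on
$\cX_\fq\otimes_{\ZZ_p}\FF_p$. For a sheaf with finite cohomology we write $h^j=\log_p\#H^j$ and
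$\chi=h^0-h^1$.
\item For a finitely generated $\ZZ_p$-module $H$ we write $\ell_m(H)=\log_p\#(H/p^mH)$. In particular,
$\ell_1(H)$ is the minimal number of generators of~$H$.
\end{itemize}
\end{notat}

\begin{thm}\label{thm:local}
Fix an integer $B\ge d$ and put $m=B|n|$. Let $\cX'\to\cX_\fq$ be finite \'etale of degree~$u$, and let
$H=H^1(\cX',\cV_n)$. Then both $\ell_m(H)$ and $\log_p\#H[p^m]$ are equal to
$$ u\,r(n)\Big(\frac{\Delta}{6}\sum_ic_i\,n_i^2+o(|n|^2)\Big)$$
as $|n|\to\infty$, uniformly in~$\cX'$.
\end{thm}

\subsection*{Modifications along Frobenius}

We need the prismatic Dieudonn\'e module of an abelian scheme. The following is contained in \cite{ALB},
\S4.5, which builds on~\cite{BS}.

\begin{thm}[Ansch\"utz, Le Bras, Bhatt, Scholze]\label{thm:prism}
Let $S$ be a perfectoid ring with tilt~$S^\flat$. Let $\varphi$ be the Frobenius of $W(S^\flat)$, and let
$\xi$ generate the kernel of Fontaine's map $W(S^\flat)\to S$. To an abelian scheme $A$ over $S$ one can
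attach a finite projective $W(S^\flat)$-module $\MM$ with a $\varphi$-linear endomorphism~$\Phi$ and an
isomorphism $\MM/\xi\MM\cong H^1_\dR(A/S)$, functorially in $A$ and compatibly with base change in~$S$, such
that
\begin{enumerate}[(i)]
\item $\Phi(\MM)$ contains $\varphi(\xi)\MM$,
\item $\Phi^{-1}(\varphi(\xi)\MM)$ is the preimage in $\MM$ of the Hodge submodule~$\omega_A$.
\end{enumerate}
\end{thm}

Let $\cE$ be a vector bundle of rank~$2$ on a scheme, $\varpi$ a global function which is not a zero divisor,
and $\cN$ a line subbundle of $\cE/\varpi\cE$. The \emph{modification of $\cE$ along~$\cN$} is
$\varpi^{-1}$ times the preimage of $\cN$ in~$\cE$. If $e_1,e_2$ is a local basis of $\cE$ such that $e_1$
generates~$\cN$, then the modification has the basis $\varpi^{-1}e_1,e_2$. In particular, it is again a
vector bundle.

\begin{prop}\label{prop:chain}
Let $J\ge1$. There are an integral scheme $\cY$ over $\ZZ_p[\varpi_J]$, a finite flat morphism
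$\pi:\cY\to\cX_\fq$ and, for each~$i$, vector bundles
$$ \pi^*\cH_i=\cE_{i,1}\subseteq\cE_{i,2}\subseteq\dots\subseteq\cE_{i,J}\subseteq p^{-1}\pi^*\cH_i$$
with the following properties, in which $Y$ is the reduced special fibre of~$\cY$.
\begin{enumerate}[(a)]
\item For $1\le j\le J$ there is an isomorphism $\Fr^{j*}(\cE_{i,j}|_Y)\cong\cH_{\phi^j\sigma_i}|_Y$.
\item If $j<J$ and $j\notin\Sigma_i$, then $\cE_{i,j+1}=\cE_{i,j}$.
\item If $j<J$ and $j\in\Sigma_i$, then $\cE_{i,j+1}$ is the modification of $\cE_{i,j}$ along a line
subbundle $\cN_{i,j}$ of $\cE_{i,j}/\varpi_j\cE_{i,j}$ such that
$(\cN_{i,j}|_Y)^{\otimes p^j}\cong\omega_{\phi^j\sigma_i}|_Y$.
\item $\cE_{i,J}|_Y$ has a line subbundle whose $p^J$-th power is isomorphic to the pull-back of
$\cK_{\phi^J\sigma_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cX^+$ be the normalisation of $\cX_\fq$ in an algebraic closure of its function field. We first
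construct the bundles on~$\cX^+$.

Take an affine open of $\cX_\fq$ which meets the special fibre and on which all $\omega_\sigma$ and
$\cH_\sigma/\omega_\sigma$ are free. Such opens cover~$\cX_\fq$. Let $\Spec S_0$ be its preimage in~$\cX^+$
and $S$ the $p$-adic completion of~$S_0$. The domain $S_0$ is normal and contains $p$-th roots of all its
elements, so the $p$-th power map $S/\varpi_1\to S/p$ is bijective. Hence $S$ is a $p$-torsion free
perfectoid ring (\cite{BMS}, Lemma~3.10). Let $t=(p,\varpi_1,\varpi_2,\dots)\in S^\flat$ and
$t_j=t^{1/p^j}$. Then $t$ is not a zero divisor, we may take $\xi=[t]-p$, and there is an isomorphism
$S^\flat/t\cong S_0/p$ which sends $t_j$ to~$\varpi_j$.

Apply Theorem~\ref{thm:prism} to $\cA$ over~$S$. Since $p$ is unramified in~$E$, the action of $\cO_E$ splits
$\MM$ into summands $\MM_\sigma$, with $\MM_\sigma/\xi\MM_\sigma=\cH_\sigma\otimes S$ and
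$\Phi(\MM_\sigma)\subseteq\MM_{\phi\sigma}$. Lift a basis of $\cH_\sigma$ whose first $\rk\omega_\sigma$ members
span $\omega_\sigma$ to a basis $e_1,e_2$ of~$\MM_\sigma$. By (i) and~(ii), the elements
\begin{equation}\label{eq:basis}
\varphi(\xi)^{-1}\Phi(e_h)\quad(h\le\rk\omega_\sigma),\qquad\Phi(e_h)\quad(h>\rk\omega_\sigma)
\end{equation}
generate $\MM_{\phi\sigma}$, and so they form a basis of it.

Fix~$i$. For $j\ge0$ let $P_j$ be the group $\MM_{\phi^j\sigma_i}/p\MM_{\phi^j\sigma_i}$, on which we let
$x\in S^\flat$ act as~$x^{p^j}$. As $S^\flat$ is perfect, $P_j$ is free of rank~$2$, and $\Phi$ induces a
\emph{linear} map $P_j\to P_{j+1}$. Moreover,
\begin{equation}\label{eq:twist}
P_j/t_jP_j=\cH_{\phi^j\sigma_i}\otimes S_0/p,
\end{equation}
where $S^\flat/t_j=S_0/\varpi_j$ acts on the right through the isomorphism
$\Fr^j:S_0/\varpi_j\to S_0/p$. The element $\varphi(\xi)$ acts on $P_{j+1}$ as the scalar~$t_j$. So, by
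\eqref{eq:basis}, the map $P_j\to P_{j+1}$ has the matrix $\mathrm{diag}(1,1)$, $\mathrm{diag}(t_j,1)$ or
$\mathrm{diag}(t_j,t_j)$, according as $\omega_{\phi^j\sigma_i}$ has rank $0$, $1$ or~$2$. In the last case we
divide the map by~$t_j$. We obtain inclusions
$$ P_0=P_1\subseteq P_2\subseteq\cdots .$$
By Lemma~\ref{lem:basic}~(a), we have $P_{j+1}=P_j$ for $j\notin\Sigma_i$. For $j\in\Sigma_i$, the module
$P_{j+1}$ is the modification of $P_j$ along the line in $P_j/t_jP_j$ that corresponds to
$\omega_{\phi^j\sigma_i}$ under~\eqref{eq:twist}.

We now transfer this chain to characteristic zero. Put
$$ b_j=1-\sum_{h\in\Sigma_i,\ h<j}p^{-h}.$$
Since $\sum_{h\ge1}p^{-h}\le1$, we have $b_j>p^{-j}$. By induction on $j\ge1$ we define $S_0$-modules
$\cE_{i,j}$ together with isomorphisms
\begin{equation}\label{eq:transfer}
\cE_{i,j}/p^{b_j}\cE_{i,j}\cong P_j/t^{b_j}P_j .
\end{equation}
For $j=1$ take $\cH_i\otimes S_0$ and use \eqref{eq:twist} for~$P_0$. If $j\notin\Sigma_i$, change nothing.
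If $j\in\Sigma_i$, transport the above line by \eqref{eq:transfer} to a line $\cN_{i,j}$ in
$\cE_{i,j}/\varpi_j\cE_{i,j}$, and let $\cE_{i,j+1}$ be the modification along it. The preimage
$\cE'=\varpi_j\cE_{i,j+1}$ of $\cN_{i,j}$ satisfies $p^{b_j}\cE_{i,j}\subseteq p^{b_{j+1}}\cE'$. Hence
$\cE'/p^{b_{j+1}}\cE'$ is a subquotient of the left hand side of~\eqref{eq:transfer}. It corresponds to the
subquotient of the right hand side formed in the same way from $t_jP_{j+1}$. This gives
\eqref{eq:transfer} for $j+1$. Note that $p\,\cE_{i,j}\subseteq\cE_{i,1}$ for all~$j$.

The construction does not depend on the bases and is compatible with shrinking the affine open. It therefore
yields vector bundles on~$\cX^+$. Properties (b) and~(c) hold by construction, and (a) follows from
\eqref{eq:twist} and~\eqref{eq:transfer}. The reduced special fibre of $\cX^+$ is a perfect scheme, so on it
$\Fr^*$ is an equivalence, and (d) follows from~(a).

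Finally, $\cX^+$ is the inverse limit of the normalisations $\cY$ of $\cX_\fq$ in the finite extensions of its
function field, and likewise for the reduced special fibres. The finitely many line subbundles and
isomorphisms involved are of finite presentation, so they descend to some~$\cY$. This scheme is finite
over~$\cX_\fq$ and normal of dimension~$2$, hence Cohen--Macaulay. As $\cX_\fq$ is regular, $\pi$ is flat.
\end{proof}

\subsection*{Two estimates}

\begin{lem}\label{lem:length}
If $H_1\to H_2\to H_3\to H_4$ is an exact sequence of finitely generated $\ZZ_p$-modules, then
$|\ell_m(H_2)-\ell_m(H_3)|\le m\,\ell_1(H_1)+m\,\ell_1(H_4)$.
\end{lem}

\begin{proof}
For every finitely generated $H$ we have
\begin{equation}\label{eq:length}
\ell_m(H)=m\rk H+\log_p\#H[p^m].
\end{equation}
Hence $\ell_m$ does not increase on passing to a submodule. Clearly it does not increase on passing to a
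quotient, it is subadditive in short exact sequences, and $\ell_m\le m\,\ell_1$. If $I$ is the image of $H_2$
in~$H_3$, it follows that $0\le\ell_m(H_2)-\ell_m(I)\le m\,\ell_1(H_1)$ and
$0\le\ell_m(H_3)-\ell_m(I)\le m\,\ell_1(H_4)$.
\end{proof}

\begin{lem}\label{lem:h1}
Let $Z$ be a projective scheme of pure dimension~$1$ over~$\FF_p$, with reduced irreducible components $Z_h$ of
multiplicities~$\mu_h$. There is a constant $A_Z$ with the following property. Let $\cW$ be a vector bundle
on~$Z$ whose restriction to each $Z_h$ is a successive extension of line bundles of degree at least
$-\delta_h$, where $\delta_h\ge0$. Then for every finite \'etale cover $Z'\to Z$ of degree~$u$ we have
$$ h^1(Z',\cW)\le u\,\rk\cW\cdot\Big(\sum_h\mu_h\delta_h+A_Z\Big).$$
\end{lem}

\begin{proof}
The functor $\cF\mapsto H^1(Z',\cW\otimes\cF)$ on coherent sheaves on $Z$ is right exact and vanishes on
sheaves with finite support. The sheaf $\cO_Z$ has a finite filtration whose quotients either have finite
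support or are non-zero ideal sheaves on some~$Z_h$, the latter occurring $\mu_h$ times. Such an ideal sheaf
contains, with finite index, the direct image of a line bundle on the normalisation $\tilde Z_h$, namely its
product with the conductor.

It therefore suffices to bound $h^1$ of the pull-back to $\tilde Z_h\times_ZZ'$ of a line bundle $\cN$ on
$\tilde Z_h$ of degree at least $-\delta_h-A'$, where $A'$ depends only on~$Z$. Choose an effective divisor
$D'$ with $\deg\cN(D')>\deg\Omega^1_{\tilde Z_h}$ and $\deg D'\le\delta_h+A''$, where $A''$ again depends only
on~$Z$. By Serre duality, $\cN(D')$ has no $H^1$ on any finite \'etale cover of~$\tilde Z_h$. So the $h^1$ in
question is at most $u\deg D'$.
\end{proof}

\subsection*{Counting the torsion}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix~$J$ and take $\pi:\cY\to\cX_\fq$ from Proposition~\ref{prop:chain}, of degree~$w$, say. Write $r=r(n)$.
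The constants implied by $O_J$ may depend on $J$ and~$\cY$, and those implied by $O$ may not. None of them
depends on $n$ or~$\cX'$.

Let $\cU$ be the direct image of $\cO_{\cX'}$ on~$\cX_\fq$, so that $H=H^1(\cX_\fq,\cV_n\otimes\cU)$. This
bundle has rank~$u$. It is self-dual by the trace form and so has degree~$0$ on every curve. On $\cY$
consider the bundles
$$ \cW=\pi^*(\cV_n\otimes\cU)\quad\subseteq\quad
   \cW'=\pi^*(\omega\otimes\cU)\otimes\bigotimes_i\Sym^{n_i}\cE_{i,J}.$$
The quotient $\cQ=\cW'/\cW$ is killed by $p^{\sum n_i}$ and hence by~$p^m$.

\medskip\noindent\emph{Step 1: passage to~$\cY$.}
Choose $b\ge0$ such that $(\pi_*\cO_\cY)(bD)$ is generated by global sections. Then $\cO(-bD)^w$ embeds into
both $\pi_*\cO_\cY$ and $\cO^w$ by maps which are isomorphisms at the generic point of~$X$. The cokernel $\cF$
of either map has support finite over~$\ZZ_p$. Therefore $\cF\otimes\cV_n\otimes\cU$ has no~$H^1$, and its
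$H^0$ is generated by $O_J(ur)$ elements. Lemma~\ref{lem:length}, applied to the two cohomology sequences,
gives
\begin{equation}\label{eq:step1}
w\,\ell_m(H)=\ell_m(H^1(\cY,\cW))+O_J(mur).
\end{equation}

\noindent\emph{Step 2: the cohomology of $\cW'$ is small.}
Let $Z=\cY\otimes_{\ZZ_p}\FF_p$, with components $Z_h$ of multiplicities~$\mu_h$, and let $w_h$ be the degree
of $Z_h\to X$. Then $\sum_h\mu_hw_h$ is $w$ times the ramification index of~$\fq$. By
Proposition~\ref{prop:chain}~(a), every $\cE_{i,j}$ has degree~$0$ on every~$Z_h$. By~(d), the restriction of
$\cE_{i,J}$ to $Z_h$ is thus an extension of two line bundles of degree $O(p^{-J}w_h)$. So Lemma~\ref{lem:h1}
applies to $\omega\otimes\bigotimes_i\Sym^{n_i}\cE_{i,J}$, with $\delta_h=O(p^{-J}w_h|n|)$, and bounds
$h^1(Z,\cW')$. By Riemann--Roch, $\chi(Z,\cW')=O_J(ur)$, so the same bound holds for $h^0(Z,\cW')$. Since
$H^j(\cY,\cW')/p$ embeds into $H^j(Z,\cW')$, we obtain
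\begin{equation}\label{eq:step2}
\ell_1(H^j(\cY,\cW'))=O(p^{-J}wur|n|)+O_J(ur)\qquad(j=0,1).
\end{equation}

\noindent\emph{Step 3: the Euler characteristic of~$\cQ$.}
We pass from $\cW$ to $\cW'$ by making one modification at a time. Consider the one from $\cE=\cE_{i,j}$ to
$\cE_{i,j+1}$, where $j\in\Sigma_i$ and $j<J$. Write $\cN=\cN_{i,j}$ and $\nu=n_i$, and let $Z^{(j)}$ be the
divisor $\varpi_j=0$ on~$\cY$. As $p^jZ^{(j)}=Z$, Proposition~\ref{prop:chain}~(c) and
Lemma~\ref{lem:basic}~(a) give
$$ \deg_{Z^{(j)}}\cN=p^{-j}\deg_{Z^{(j)}}\omega_{\phi^j\sigma_i}=p^{-2j}w\Delta .$$
For $0\le b\le\nu$ put $\cG_b=\Sym^\nu\cE_{i,j+1}\cap\varpi_j^{-b}\Sym^\nu\cE$. These sheaves increase from
$\Sym^\nu\cE$ to $\Sym^\nu\cE_{i,j+1}$. In terms of a local basis $e_1,e_2$ of $\cE$ with $e_1$
generating~$\cN$, the sheaf $\cG_b$ has the basis
$$ \varpi_j^{-\min(h,b)}e_1^he_2^{\nu-h}\qquad(0\le h\le\nu).$$
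Hence multiplication by $\varpi_j^b$ induces an isomorphism
$$ \cG_b/\cG_{b-1}\cong\cN^{\otimes b}\otimes\Sym^{\nu-b}(\cE/\varpi_j\cE)$$
of vector bundles on~$Z^{(j)}$. We tensor this with the remaining factors. They have total rank
$ur/(\nu+1)$ and, except for~$\omega$, degree~$0$. By Riemann--Roch on $Z^{(j)}$, this modification contributes
$$ \frac{ur}{\nu+1}\sum_{b=1}^{\nu}(\nu-b+1)\big(b\,p^{-2j}w\Delta+O_J(1)\big)
   =ur\Big(\frac{\nu(\nu+2)}{6}\,p^{-2j}w\Delta+O_J(\nu)\Big)$$
to $\chi(\cQ)$. Summing over $i$ and~$j$, and using $\sum_{j\ge J}p^{-2j}\le p^{-J}$, we find
\begin{equation}\label{eq:step3}
\chi(\cQ)=wur\,\frac{\Delta}{6}\sum_ic_in_i^2+O(p^{-J}wur|n|^2)+O_J(ur|n|).
\end{equation}

\noindent\emph{Step 4: conclusion.}
Consider the exact sequence
$$ H^0(\cY,\cW')\to H^0(\cY,\cQ)\to H^1(\cY,\cW)\to H^1(\cY,\cW')\to H^1(\cY,\cQ)\to0 .$$
Since $p^m$ kills~$\cQ$, we have $h^j(\cQ)=\ell_m(H^j(\cY,\cQ))$, and in particular
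$h^1(\cQ)\le m\,\ell_1(H^1(\cY,\cW'))$. Together with Lemma~\ref{lem:length} this gives
$$ \big|\ell_m(H^1(\cY,\cW))-\chi(\cQ)\big|\le m\,\ell_1(H^0(\cY,\cW'))+2m\,\ell_1(H^1(\cY,\cW')).$$
Now insert \eqref{eq:step1}, \eqref{eq:step2} and~\eqref{eq:step3}, and divide by~$w$. The result is
$$ \ell_m(H)=ur\Big(\frac{\Delta}{6}\sum_ic_in_i^2+O(p^{-J}|n|^2)+O_J(|n|)\Big).$$
As $J$ is arbitrary, this proves the assertion about $\ell_m(H)$, for every $B\ge d$. Applying it to $B$ and
to~$2B$ and using \eqref{eq:length}, we get
$$ m\rk H\le\ell_{2m}(H)-\ell_m(H)=o(ur|n|^2).$$
The assertion about $H[p^m]$ now follows from~\eqref{eq:length}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Theorem~\ref{thm:local} accounts for the part of $T_n=T_n(\cX)$ that is killed by $b^{|n|}$, for any fixed
integer~$b$. We show first that the rest is negligible.

\subsection*{Large primes and large orders}

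\begin{prop}\label{prop:tail}
For every $\varepsilon>0$ there is an integer $b\ge1$ such that
$$ \log\#\big(b^{|n|}T_n\big)\le\varepsilon\,r(n)\,|n|^2$$
whenever $|n|$ is sufficiently large.
\end{prop}

\begin{proof}
Let $\rho$, $a$ and $A$ be as in Proposition~\ref{prop:small}. Fix a large~$k$, and take $l$, $m_1$ and the
sets $U_i$ from that proposition. Write $n_i=lq_i+n_i'$ with $0\le n_i'<l$, and put $q=\sum_iq_i$. There are
only finitely many possibilities for~$n'$, so we can choose $m_0\ge1$ such that
$H^1(\cX,\cV_{n'}(m_0D))=0$ for all of them. Put
$$ m=m_1q+m_0\le\frac{ad}{k}\,|n|+m_0 .$$
We have the exact sequence
\begin{equation}\label{eq:principal}
H^0(\cX,\cV_n(mD))\to H^0(\cX,\cV_n(mD)/\cV_n)\to H^1(\cX,\cV_n)\to H^1(\cX,\cV_n(mD)).
\end{equation}
Let $\Gamma\subseteq H^1(\cX,\cV_n)$ be the cokernel of its first map.

\medskip\noindent\emph{Step 1: the last term has small exponent.}
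On $\cX_K$ the bundle $\cW_i=(\Sym^l\cH_i)(m_1D)$ is semistable of slope $m_1\ge2g$, by
Lemma~\ref{lem:basic}~(b), and hence generated by global sections. So there are maps $\cO_\cX^{\,t}\to\cW_i$
whose cokernels are killed by an integer $b_0\ge1$.

Let $\cV$ be one of the bundles $\cV_n(mD)$, and let $\cV'$ be the one obtained by increasing $q_i$ by~$1$.
The multiplication map $\cW_i\otimes\cV\to\cV'$ is surjective. We thus get a map $\cV^{\oplus t}\to\cV'$ whose
cokernel is killed by~$b_0$. The functor $H^1(\cX,-)$ is right exact on coherent sheaves. So if an integer $c$
kills $H^1(\cX,\cV)$, then $b_0c$ kills $H^1(\cX,\cV')$. By induction, $b_0^q$ kills $H^1(\cX,\cV_n(mD))$.
With $b=b_0^d$, it follows from \eqref{eq:principal} that
$$ b^{|n|}T_n\subseteq\Gamma_\tors .$$

\noindent\emph{Step 2: the first term is spanned over $K$ by small sections.}
Let $\PP$ be the fibre product over $\cX_K$ of the projective bundles $\Proj\Sym\cH_i$, with tautological line
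bundles $\cO_i(1)$. On $\PP$ put $\cG_i=\cO_i(l)(m_1D)$ and
$\cF_{n'}=\omega(m_0D)\otimes\bigotimes_i\cO_i(n_i')$. Then
$$ H^0(\cX_K,\cV_n(mD))=H^0\Big(\PP,\ \cF_{n'}\otimes\bigotimes_i\cG_i^{\otimes q_i}\Big).$$
Let $K[U]$ be the polynomial ring on the disjoint union of the~$U_i$. Since $U_i$ generates~$\cG_i$, the
algebra $\bigoplus_{(q_i)}\bigotimes_i\cG_i^{\otimes q_i}$ is a quotient of $\cO_\PP\otimes K[U]$. Its tensor
product with $\cF_{n'}$ is therefore a coherent sheaf on $\PP\times\Spec K[U]$. As $\PP$ is proper, the global
sections of this sheaf form a finitely generated $K[U]$-module.

For each~$n'$ choose finitely many homogeneous generators of this module, and scale them so that they are
defined over~$R$. Then $H^0(\cX_K,\cV_n(mD))$ is spanned by elements $s\in H^0(\cX,\cV_n(mD))$, each of which
is the product of one generator and $q$ elements of the~$U_i$. They satisfy
$$ \|s\|\le A_k(Ak)^{lq}\le A_k(Ak)^{d|n|},$$
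where $A_k\ge1$ depends on $k$ but not on~$n$.

\medskip\noindent\emph{Step 3: a determinant.}
Write $r=r(n)$. The second term of \eqref{eq:principal} is $R^{mr}$, and the first map sends a section $s$ to
its coefficients $s_{e,h}$ with $h<m$. For the sections of Step~2 and for $v\mid N\infty$, these satisfy
$$ |s_{e,h}|_v\le Q:=\rho^{-m}A_k(Ak)^{d|n|}.$$
Let $\Lambda\subseteq R^{mr}$ be the image of the first map and $\Lambda^{\mathrm{sat}}$ its saturation, so that
$\Gamma_\tors=\Lambda^{\mathrm{sat}}/\Lambda$. Let $t\le mr$ be the rank of~$\Lambda$. Choose $t$ of the
sections of Step~2 and $t$ coordinates such that the corresponding minor $\delta\in R$ is not zero. The
projection to these coordinates is injective on $\Lambda^{\mathrm{sat}}$, and the image of $\Lambda$ has index at
most $\#(R/\delta R)$ in~$R^t$. By the product formula,
$$ \#\Gamma_\tors\le\#(R/\delta R)=\prod_{v\mid N\infty}|\delta|_v^{[K_v:\QQ_v]},
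   \qquad\text{and}\qquad |\delta|_v\le(mrQ)^{mr}.$$
Inserting the bound for~$m$, we obtain
$$ \limsup_{|n|\to\infty}\frac{\log\#\Gamma_\tors}{r\,|n|^2}
   \le\Big(\sum_{v\mid N\infty}[K_v:\QQ_v]\Big)\,\frac{ad}{k}
      \Big(\frac{ad}{k}\log\frac1\rho+d\log(Ak)\Big).$$
Since $\rho$, $a$ and $A$ do not depend on~$k$, the right hand side is smaller than $\varepsilon$ if $k$ is
large.
\end{proof}

\subsection*{Summing over the primes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p\nmid N$. If the primes $\fq$ above $p$ are weighted by $[K_\fq:\QQ_p]/[K:\QQ]$, then $\Frob_\fq$ is
uniformly distributed in its conjugacy class $\Frob_p$. Hence
\begin{equation}\label{eq:euler}
\sum_\fq\frac{[K_\fq:\QQ_p]}{[K:\QQ]}\,c_i(\fq)\log p
=\sum_{p\nmid N}\sum_{j\ge1}\alpha_i(\Frob_p^j)\,\frac{\log p}{p^{2j}}=C_i ,
\end{equation}
the last equality being the logarithmic derivative of the Euler product. The series converges and has
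non-negative terms. As $G$ acts transitively on the embeddings of~$F$, the function $\alpha_i$ is not zero.
So $C_i>0$ by Chebotarev's theorem.

Apply Theorem~\ref{thm:local} with $\cX'=\cX_\fq$. The torsion submodule of $H$ is then $T_n[\fq^\infty]$, and
we obtain the lower bound in~(b). Summing it over larger and larger finite sets of primes and using
\eqref{eq:euler} gives the lower bound in~(a).

For the upper bounds, let $\varepsilon>0$ and take $b$ from Proposition~\ref{prop:tail}. If $|n|$ is large,
then every submodule $T\subseteq T_n$ satisfies
$$ \log\#T=\log\#T[b^{|n|}]+\log\#\big(b^{|n|}T\big)\le\log\#T[b^{|n|}]+\varepsilon\,r(n)\,|n|^2 .$$
The module $T_n[b^{|n|}]$ is supported at the finitely many $\fq$ dividing~$b$. Its $\fq$-part is bounded by
Theorem~\ref{thm:local}, with any $B\ge\max(d,v_p(b))$. Taking $T=T_n[\fq^\infty]$ gives the upper bound
in~(b). Taking $T=T_n$ and using \eqref{eq:euler} gives the one in~(a), because $\sum_iC_in_i^2$ is at least a
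positive multiple of~$|n|^2$.
\end{proof}

\subsection*{Growth with the level}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
(a) Choose a finite set of primes $\fq$ which contributes at least $(1-\varepsilon/2)C_i$ to \eqref{eq:euler}
for every~$i$. Apply Theorem~\ref{thm:local} to $\cX'$ at these primes, and compare the sum of the resulting
lower bounds with Theorem~\ref{thm:main}~(a).

(b) Let $H$ be the completion of $H^1(\cX',\cV_n)$ at~$\fq$, and put $m=d|n|$. On the fibres of $\cX'$ the
bundle $\cV_n$ has Euler characteristic~$0$, because $\deg\omega=g-1$ and the cover is \'etale. Hence
$$ \dim_{R/\fq}M_n(\cX';R/\fq)=\dim_{R/\fq}H/\fq H\ge\frac{\ell_m(H)}{m\,[K_\fq:\QQ_p]},$$
and the first inequality follows from Theorem~\ref{thm:local}. By Lemma~\ref{lem:basic}~(b), the bundle
$\cV_n(-gD)$ is semistable of negative slope on each component of~$\cX'_K$, so it has no sections. Thus
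$M_n(\cX';K)$ embeds into the sections of $\cV_n/\cV_n(-gD)$, which gives the second inequality.
\end{proof}

\section{Examples}\label{sec:examples}

The first example makes all the data explicit. The second shows that the large weights need not enter
symmetrically.

\subsection*{Example $F=\QQ(\sqrt5)$, $N=5$}

Let $E=K=\QQ(\zeta_5)$, and let $\cX$ be the Fermat quintic over $R=\ZZ[\zeta_5,1/5]$, with affine equation
$v^5+w^5=1$. It has genus~$6$. Put $t=v^5$ and consider the curves
$$ y^5=x(x-1)(x-t)$$
of genus~$4$. Above $t=0,1,\infty$ they degenerate into two curves of genus~$2$ meeting in one point, so their
Jacobians form an abelian scheme over all of~$\cX$, with an action of $\ZZ[\zeta_5]$. The bundles
$\omega_\sigma$ have ranks $0$, $1$, $1$ and~$2$. The period map at $\tau_1$ is the Schwarz map of the triangle
with three angles~$\pi/5$. It is therefore unramified on~$\cX$, and $\deg\omega=5$.

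A prime $p\equiv\pm1\pmod5$ has $c_2(\fq)=0$. For $p\equiv\pm2\pmod5$, the set $\Sigma_2(\fq)$ consists of
the odd positive integers, and $c_2(\fq)=p^2/(p^4-1)$. In weight $(1,k)$, Theorem~\ref{thm:main} thus reads
$$ \frac14\log\#T_{k-2}(\cX)\sim\frac56\,C_2\,k^3,\qquad
   C_2=\sum_{p\equiv\pm2\,(5)}\frac{p^2\log p}{p^4-1}=0.39\ldots .$$
The primes $2$ and $3$ together account for about $78$ per cent of the leading term.

\subsection*{Example $F=\QQ(\cos\frac{2\pi}{7})$}

Here $G\cong(\ZZ/7\ZZ)^\times/\{\pm1\}$. Let $\gamma$ be the class of~$2$, and number the embeddings so that
$\tau_1=\gamma\tau_2=\gamma^2\tau_3$. Primes $p\equiv\pm1\pmod7$ do not contribute to the leading term. For
$p\equiv\pm2\pmod7$ we have
$$ c_2(\fq)=\frac{p^4}{p^6-1},\qquad c_3(\fq)=\frac{p^2}{p^6-1},$$
and for $p\equiv\pm3\pmod7$ the two values are exchanged. So at a prime $p\equiv\pm2\pmod7$ not dividing~$N$,
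the torsion in weight $(1,k,2)$ is asymptotically $p^2$ times as long as the torsion in weight $(1,2,k)$.

\end{document}
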